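\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{NNprop}{Proposition}
\theoremstyle{definition}
\newtheorem{defs}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Hr}{H^1_{\mathrm{rel}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

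\title{Horocycle invariant measures on strata of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32G15. Secondary: 37A17, 37D40, 30F30}
\keywords{Translation surfaces, horocycle flow, measure classification, Forni bundle}

\begin{document}

\begin{abstract}
We classify, on any stratum of Abelian differentials, the ergodic probability measures of the horocycle flow that give no mass to surfaces with a horizontal saddle connection. They correspond bijectively to pairs made of an affine invariant manifold and a compact orbit closure of its monodromy in the normal bundle. Each of them is a Lebesgue measure on a submanifold that is explicit in period coordinates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This paper is about the action of $G=SL_2(\RR)$ on a stratum $\cH$ of translation surfaces of area one. We write
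\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_v=\begin{pmatrix}1&v\\0&1\end{pmatrix},\qquad A=\{a_t\},\quad U=\{u_v\},\quad B=AU .
\]
The action of $U$ is the horocycle flow.

Counting saddle connections on a flat surface leads to two questions. The first is to compute the Siegel--Veech constants, which is done by describing a neighborhood of the boundary of the stratum \cite{EMZ,MZ,B}. The second is to know which measure governs the count on a given surface. The measures that arise there are invariant under $U$. Eskin and Mirzakhani \cite{EM} proved that ergodic $B$-invariant measures are affine. The corresponding problem for $U$, which asks for an analogue of Ratner's theorem \cite{Ra}, is raised in \cite[\S2.6]{EMM}.

It has been solved for branched covers of Veech surfaces \cite{EMS,EMaM}, for the eigenform loci of genus two \cite{CW,BSW}, and in a weak form for some other manifolds of rank one \cite{CWY}. For arbitrary strata, Forni \cite{Fo2} described the images $a_t\nu$ of a $U$-invariant measure outside a set of times of density zero. On the other hand, several of Ratner's theorems fail in strata. Horocycle orbit closures can have fractional dimension \cite{CSW}, and limits of ergodic measures need not be ergodic \cite{CKS}.

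We show that measure rigidity does hold. Let $(x,y)$ be the real and imaginary parts of the periods. An affine invariant manifold $N$ is locally given by $x,y\in V$, where $V$ is a flat subbundle of the relative cohomology $\Hr$. Let $\cO$ be the closure of a \emph{bounded} orbit of the monodromy of $N$ in $\Hr/V$. The local equations
\begin{equation}\label{model}
y\in V,\qquad x \bmod V\in\cO,\qquad \text{area}=1
\end{equation}
are preserved by $U$. In section \ref{twist} we construct a $U$-invariant probability measure $\mu_{N,\cO}$, which is the natural Lebesgue measure on an immersed manifold with these equations. For $\cO=\{0\}$ it is the affine measure $\mu_N$.

\begin{MT}
The map $(N,\cO)\mapsto\mu_{N,\cO}$ is a bijection onto the set of ergodic $U$-invariant probability measures on $\cH$ that give no mass to surfaces with a horizontal saddle connection.
\end{MT}

There is no assumption on the stratum or on $N$. Marked points are allowed, and quadratic differentials are covered through their canonical double covers. The condition on saddle connections says exactly that $a_{-t}\nu$ does not escape to the boundary as $t\to+\infty$. We do not treat the measures that do escape.

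\begin{cor}\label{c1}
For such a measure $\nu$, the measures $a_{-t}\nu$ converge to an affine measure $\mu_N$ as $t\to+\infty$. If the Forni bundle of $N$ vanishes, for instance if there is no zero Lyapunov exponent in absolute cohomology, then $\nu$ is the image of $\mu_N$ under a real Rel translation.
\end{cor}

\begin{cor}\label{c2}
On a connected component of a stratum, the Masur--Veech measure is the only $U$-invariant probability measure for which the coordinates of $y$ are almost surely linearly independent over $\overline{\mathbb Q}$.
\end{cor}

\subsection{Basic definitions}
We replace $\cH$ by a connected finite cover which is a manifold and on which the singularities are labelled. Invariant measures lift to this cover, the results quoted below hold in it, and our statements refer to it.

We denote by $p:\Hr\to H^1$ the projection to real absolute cohomology. Its kernel is a trivial bundle. Cohomology classes are always moved by parallel transport. We use the Hodge norm on $H^1$, and the norm and distance of \cite{AGY} on $\Hr$ and $\cH$. Under $a_t$ the norm of a class changes by a factor at most $e^{|t|}$, and distances by a factor at most $e^{2|t|}$.

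Let $H^0(\omega)$ be the symplectic orthogonal of $px,py$. By \cite{Fo1} there is a continuous function $\Lambda:\cH\to[0,1)$ such that
\begin{equation}\label{forni}
\Bigl|\frac{d}{dt}\log\|\beta\|_{a_t\omega}\Bigr|\le\Lambda(a_t\omega)\qquad\text{for }\beta\in H^0(\omega).
\end{equation}

For a measure $\nu$ we put $\nu_t=a_t\nu$. The letters $v,v',v_i$ denote independent uniform variables in $[0,1]$. For random quantities, $O(\cdot)$ and $o(\cdot)$ are meant in probability. The constants $C,c>0$ may change from line to line.

\subsection{Affine invariant manifolds}
We regard $N$ as a manifold immersed in $\cH$. We put $H=p(V)$ and $R=V\cap\ker p$. We denote by $\Pi$ the plane spanned by $px,py$, and we put $W=H\cap H^0$, $n=\dim W$ and $d=2n$. The group $\mathbb L=G\ltimes(\RR^2\otimes R)$ acts locally on $N$. Its local orbits are the level sets of $\Pi$, and they have codimension $d$. We use the following results.

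\begin{itemize}
\item[(A1)] \cite{EM,EMM} The ergodic $B$-invariant probability measures are the $\mu_N$, and there are countably many of them. They are ergodic for $A$ and for $U$. A closed $G$-invariant set is a finite union of affine invariant manifolds. This applies to the self-intersection locus of $N$.

\item[(A2)] \cite[Proposition 2.13]{EMM} For each closed $G$-invariant set $X$, possibly empty, there is an $SO(2)$-invariant function $f_X:\cH\to[1,\infty]$. It is infinite on $X$, it is locally bounded on $\cH\setminus X$, and its sublevel sets are relatively compact in $\cH\setminus X$. It satisfies $f_X(g\omega)\le C\|g\|^Cf_X(\omega)$. There is $b$ such that, for any $\eps>0$ and all large $t$, its mean over $a_tSO(2)\omega$ is at most $\eps f_X(\omega)+b$. By its construction in \cite[\S10]{EMM}, on each compact set $f_X\le C\dist(\cdot,X)^{-C}$. For a union we take the sum of the functions.

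\item[(A3)] \cite{MW} For each $\eps>0$ there is a compact set in which every horocycle without horizontal saddle connection spends a set of times of lower density at least $1-\eps$.

\item[(A4)] \cite{AEM,Wr,Fi1,Fi2} The cone over $N$ is algebraic, and $V$ is defined over a totally real number field. There is a flat decomposition $H^1=H\oplus F\oplus E$, orthogonal for the symplectic and the Hodge forms. The \emph{Forni bundle} $F$ is the largest $G$-invariant subbundle with zero exponents. On $F$, the Hodge norm and the Hodge star are flat. The bundle $E$ is an orthogonal sum of continuous $G$-irreducible subbundles with positive top exponent. Every isotropic $G$-invariant subbundle has zero exponents \cite[Appendix A]{EM}.

\item[(A5)] \cite[Theorems 1.1 and 1.2]{EFW} The algebraic hull of the cocycle is $Sp(\Pi)\times Sp(W)$ on $H$, and the full symplectic group on the other Galois conjugates of $H$. On $F$ it is the closure $\Theta$ of the monodromy group.

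\item[(A6)] \cite{BEW} For an integrable $G$-irreducible cocycle over $\mu_N$, any $B$-invariant probability measure on the projectivized bundle that projects to $\mu_N$ is carried by the top Lyapunov subspace.
\end{itemize}

Let $\widehat N\to N$ be the flat principal $\Theta$-bundle. By (A5) and the Mautner phenomenon, the Haar lift of $\mu_N$ to $\widehat N$ is ergodic for $A$ and for $U$. By Furstenberg's lemma on compact extensions, it is the only $U$-invariant lift of $\mu_N$. The same then holds for any associated bundle with homogeneous fiber.

\subsection{Examples}
Each $z\in\ker p$ is fixed by the monodromy. If $\cO$ is the class of $z$, then $\mu_{N,\cO}$ is the image of $\mu_N$ under the real Rel translation $\Rel_z:x\mapsto x+z$. These measures appear in \cite{CW,BSW}. To our knowledge, deformations along $F$ were first considered by Smillie and Weiss.

In general $\cO$ does not lift to a bounded orbit in $\Hr$. For example, let $N$ be the orbit of the Eierlegende Wollmilchsau with one free marked point. Then $F$ has dimension four, and $R$ is the line that moves the marked point. Any nonzero $\beta\in F$ has a lift with finite orbit in $\Hr/V$. But moving the marked point around a closed curve $\gamma$ changes every lift to $\Hr$ by $\beta(\gamma)$ times a generator of $R$. So the manifold \eqref{model} is not obtained by translating $N$ along a flat section. It is glued from local translates by nontrivial Rel translations.

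\subsection{Reader's guide}
The proof has four steps. Section \ref{tools} collects the estimates that they use.
\begin{enumerate}
\item In section \ref{attract} we show that $\nu$-almost every surface is obtained from a surface of a fixed manifold $N$ by adding a class $\xi$ to $x$. The component of $\xi$ in $E$ can be removed equivariantly.
\item In section \ref{clt} we show that the component in $F$ produces a Gaussian drift in a subspace $Y$ of $R$.
\item In section \ref{dimension} we show that $\nu_{-t}$ has almost full dimension transversally to the orbits of $\mathbb L$.
\item In section \ref{drift} we deduce that $\nu$ has additional invariance, in particular under $Y$. In section \ref{end} this allows us to move $\nu$ back to $N$ and to apply (A1). We then show that the component in $E$ was zero.
\end{enumerate}

Step (3) follows the scheme of \cite{LMW}, which combines a closing lemma with a projection theorem. Its treatment of boxes with unequal sides is inspired by the multislicing of B\'enard and He \cite{BH} and by the local entropy averages of \cite{HS}. Step (4) combines Ratner's shearing \cite{Ra} with an entropy count in the manner of \cite{MT}. In our case the shearing is driven in part by a central limit theorem, of the kind known for Bloch functions \cite{Ma}.

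\section{Recurrence and growth along horocycles}\label{tools}

\subsection{Large deviations}
Fix $\tau$ such that $e^{2\tau}$ is an integer. Let $v^{(k)}$ be the truncation of $v$ to $k$ digits in base $e^{2\tau}$. The points $\omega^{(k)}=a_{k\tau}u_{v^{(k)}}\omega$ form a Markov chain, and $a_{k\tau}u_v\omega\in u_{[0,1]}\omega^{(k)}$. The first lemma is standard (compare \cite{At}).

\begin{lem}\label{rec}
Let $X$ be closed and $G$-invariant. Then $\EE f_X(a_tu_v\omega)\le Ce^{-ct}f_X(\omega)+C$ for $t\ge0$. Moreover, there are a compact set $K\subset\cH\setminus X$ and $\delta>0$ with the following property for all large $\tau$. The probability that fewer than $\delta k$ of the points $\omega^{(0)},\dots,\omega^{(k-1)}$ lie in $K$ is at most $f_X(\omega)e^{-ck}$.
\end{lem}

\begin{proof}
The element $a_\tau u_v$ is a bounded left multiple of $a_\tau$ times a rotation, whose angle has bounded density. So (A2) gives $\EE f_X(\omega^{(1)})\le f_X(\omega)/4+b'$, with $b'\ge1$ independent of $\tau$. Iterating gives the first claim. Let $K$ be the closure of $\{f_X\le4b'\}$, and let $j$ be the number of visits to $K$ before time $k$. Then $2^{k-j}(2b')^{-j}f_X(\omega^{(k)})$ is a supermartingale, which gives the second claim.
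\end{proof}

The point $a_tu_v\omega$ has holomorphic coordinate $v+ie^{-2t}$ on the Teichm\"uller disc of $\omega$. The Laplacian there is $\Delta=\partial_t^2+2\partial_t+4e^{-4t}\partial_v^2$. If $\varphi$ is smooth and $\kappa$-Lipschitz on the disc, then $|\partial_v\varphi|\le C\kappa e^{2t}$. Integrating $\Delta\varphi$, we get for any interval $I\subset[0,1]$
\begin{equation}\label{green}
2\int_I\bigl(\varphi(a_Lu_v\omega)-\varphi(\omega)\bigr)\,dv=\int_0^L\!\!\int_I\Delta\varphi\,dv\,dt+O(\kappa).
\end{equation}
Suppose that $\varphi$ is subharmonic. Then the increments of $\varphi(\omega^{(k)})$ have conditional mean at least $-C\kappa$, whatever $\tau$ is. Azuma's inequality, with $\tau$ large, gives for each $\eps>0$
\begin{equation}\label{azuma}
\mathbb P\bigl(\varphi(a_Lu_v\omega)\le\varphi(\omega)-\eps L\bigr)\le Ce^{-cL}.
\end{equation}
This applies to the logarithm of the Hodge norm of a flat vector of $H^1$ or of $\wedge^2H^1\otimes\mathbb C$. Indeed, this logarithm is a convex function on the Siegel space, and the period map is holomorphic, hence harmonic.

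\subsection{Generic growth}
We say that a sequence $(\omega_k,L_k)$ in $N\times\RR_+$ is \emph{generic} if $L_k\to\infty$ and if, for each closed invariant $X\subsetneq N$, we have $f_X(\omega_k)\le L_k$ for large $k$.

\begin{lem}\label{growth}
Let $(\omega_k,L_k)$ be generic. Then the law of $a_tu_v\omega_k$, for $t$ uniform in $[0,L_k]$, converges to $\mu_N$. Consider moreover a continuous $G$-irreducible tensor bundle over $N$, with top exponent $\lambda$, and unit vectors $\beta_k$ over $\omega_k$. Then the norm of $\beta_k$ at $a_{L_k}u_v\omega_k$, and the norm of the cocycle, are both $e^{(\lambda+o(1))L_k}$.
\end{lem}

\begin{proof}
Any limit of the laws is $B$-invariant. By Lemma \ref{rec} it is a probability measure that gives no mass to any $X\subsetneq N$, so it is $\mu_N$. As $\mu_N$ is $A$-ergodic, the empirical measures of the individual geodesic segments also converge to $\mu_N$ in probability. Cutting these segments into long pieces of fixed length gives the upper bound.

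Next we average the lines spanned by the transported vectors in the same way. Any limit is $B$-invariant, so by (A6) the mean growth rate of $\beta_k$ tends to $\lambda$. Together with the upper bound, this gives convergence in probability.
\end{proof}

By a diagonal argument, for each $\eps$ there is one set $X\subsetneq N$ such that these conclusions hold up to $\eps$ whenever $L$ is large and $f_X(\omega)\le L$. In particular they hold in probability for random points at which every $f_X$ is tight.

\subsection{Horizontal translations}
We call $\omega$ \emph{recurrent} if there is a compact set that $a_{-t}\omega$ visits at a set of times $t\ge0$ with positive lower density and gaps $o(t)$. Such a surface has no horizontal saddle connection.

\begin{lem}\label{transl}
Let $\omega$ be recurrent, and let $\xi\in\Hr$ satisfy $\langle p\xi,py\rangle=0$. Then $e^{-t}\|\xi\|_{a_{-t}\omega}$ tends to zero exponentially. If $\|p\xi\|_{a_{-t}\omega}$ itself tends to zero exponentially, then exactly one lift of $p\xi$ to $\Hr$ has the same property.
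\end{lem}

\begin{proof}
We have $p\xi\in\RR py\oplus H^0$. So \eqref{forni} gives $\|p\xi\|_{a_{-t}\omega}\le Ce^{\lambda t}$ for some $\lambda<1$. Let $t_j$ be return times, with gaps between $1$ and $o(t_j)$. Let $\xi_j$ be a lift of $p\xi$ of minimal norm at time $-t_j$. Then $\xi_{j+1}-\xi_j$ lies in the trivial bundle $\ker p$, and its size is at most $e^{o(t_j)}\|p\xi\|_{a_{-t_j}\omega}$. Summing over $j$ gives the first claim. In the second case the $\xi_j$ converge to the required lift. It is unique because no nonzero element of $\ker p$ tends to zero.
\end{proof}

It follows that the segment from $(x,y)$ to $(x+\xi,y)$ exists in $\cH$, since its image under $a_{-t}$ is short at a large return time. We denote its end point by $\omega+\xi$. This surface is recurrent and backward asymptotic to $\omega$. We have
\[
u_v(\omega+\xi)=u_v\omega+\xi,\qquad a_t(\omega+\xi)=a_t\omega+e^t\xi .
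\]
For $z\in\ker p$ we write $\Rel_z\omega=\omega+z$. If $z\in R$, this map is a local translation of $N$, so it preserves $\mu_N$.

\section{The attracting manifold}\label{attract}

From now on, $\nu$ is an ergodic $U$-invariant probability measure without horizontal saddle connections. By (A3) the family $(\nu_t)$ is tight. We often use the following remark. If $\omega$ has law $\nu_t$, then so has $u_v\omega$. Hence the estimates of section \ref{tools} apply to geodesic segments issued from $\nu_t$.

\subsection{Backward limits}
We say that a closed $G$-invariant set $X$ \emph{attracts} $\nu$ if $\dist(a_{-t}\omega,X)\to0$ in probability.

\begin{prop}\label{attached}
There is a smallest set $N$ that attracts $\nu$, and it is an affine invariant manifold. Moreover:
\begin{itemize}
\item[(a)] For each closed invariant $X\subsetneq N$, we have $\nu_t(f_X>e^\ell)\le Ce^{-c\ell}$ for all $t$ and $\ell$.
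\item[(b)] The Ces\`aro averages of $\nu_{-t}$ converge to $\mu_N$.
\item[(c)] Almost every $\omega$ is recurrent and can be written $\omega=\omega_0+\xi$, with $\omega_0\in N$ and $p\xi\in F\oplus E$. The class $\xi$ is unique modulo $R$.
\end{itemize}
\end{prop}

We then say that $\nu$ is \emph{attached} to $N$.

\begin{proof}
Let $X$ be any closed invariant set, and let $\eta$ be small. By Lemma \ref{rec} and Markov's inequality,
\[
\nu\bigl\{f_X(a_t\omega)>e^\ell,\ f_X(a_{t-\eta\ell}\omega)\le e^{\ell+c\eta\ell/2}\bigr\}\le Ce^{-c\eta\ell/2}+Ce^{-\ell}.
\]
We iterate this backward in time. The values of $\ell$ grow geometrically, so the errors add up to at most $Ce^{-c'\ell}$. Outside these errors, $f_X(a_t\omega)>e^\ell$ implies that $f_X$ grows exponentially along the backward orbit. This includes the intermediate times, because $\eta$ is small.

Exponential growth is a $U$-invariant property. So either it holds almost surely, and then $X$ attracts $\nu$, or the bound in (a) holds for $X$, and then $X$ does not attract $\nu$. Hence, if a finite union attracts $\nu$, so does one of its members. By tightness, the intersection of two attracting sets is attracting. This proves the existence of $N$, and (a). Then (b) follows from (A1).

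Let $X$ be the self-intersection locus of $N$. By (a), Lemma \ref{rec} and the Borel--Cantelli lemma, almost every $\omega$ is recurrent to a compact subset of $\cH\setminus X$. By (A2), at a large return time $t$ the point $a_{-t}\omega$ is within $e^{-ct}$ of a unique local sheet of $N$. The gaps are $o(t)$, so the flow carries each of these sheets to the next one. Their spaces $V$ therefore define a single subspace $V$ at $\omega$.

At time $-t$, the class $e^ty$ is within $Ce^{-ct}$ of $V$. So at time $0$, the class $y$ is within $Ce^{-ct}$ of $V$. Hence $y\in V$. Write $x=x_0+\xi$, with $x_0\in V$ and $p\xi\in F\oplus E$. By Lemma \ref{transl}, the point $a_{-t}(\omega-\xi)$ lies on the local sheet at large return times, so $\omega-\xi\in N$. Any other decomposition leads to the same sheets and the same $V$. This gives uniqueness.
\end{proof}

By (a) and Lemma \ref{rec} with $X=\emptyset$, there is $\lambda_*<1$ such that, for all $t$ and $L$,
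\begin{equation}\label{gap}
\nu_t\Bigl\{\int_0^L\Lambda(a_{t'}\omega)\,dt'>\lambda_*L\Bigr\}\le Ce^{-cL}.
\end{equation}

\subsection{Construction of the measures $\mu_{N,\cO}$}\label{twist}
Let $\cT$ be the set of pairs $(\omega_0,\xi)$ with $\omega_0\in N$ recurrent and $p\xi\in F$. We put $\omega=\omega_0+\xi$. A subspace $Y\subset R$ acts on $\cT$ in two commuting ways:
\[
z\cdot(\omega_0,\xi)=(\omega_0,\xi+z),\qquad z*(\omega_0,\xi)=(\omega_0-z,\xi+z).
\]
The first action fixes $\omega_0$ and the second fixes $\omega$. Both commute with $U$.

Choose a smooth family of linear projections $\zeta_\omega:\Hr\to Y$. The functions $\zeta_{\omega_0}(\xi)$ and $\zeta_\omega(\xi)$ identify the orbits of the first and of the second action with $Y$. So a $\sigma$-finite measure $\fm$ that is invariant under both actions can be divided by the Lebesgue measure of $Y$ in two ways. We obtain a measure $\fm^\flat$ on pairs $(\omega_0,\xi\bmod Y)$ and a measure $\fm^\sharp$ on pairs $(\omega,\xi\bmod Y)$. Each of them determines $\fm$.

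\begin{lem}\label{mass}
Assume that $\fm$ is $U$-invariant and that one of $\fm^\flat,\fm^\sharp$ is a probability measure. Then so is the other one. Moreover, the difference between the images of $a_{-t}\fm^\flat$ and $a_{-t}\fm^\sharp$ in $\cH$ tends weakly to zero.
\end{lem}

\begin{proof}
The measures $a_{-t}\fm^\flat$ and $a_{-t}\fm^\sharp$ are the two quotients of $e^{-t\dim Y}a_{-t}\fm$. Let $\varphi\in C_c(\cH)$, and let $\psi$ be a smooth bump function on $Y$, of integral one and width $\eps$. The integrals of $\varphi$ for the two quotients are the integrals of $\varphi(\omega_0)\psi(\zeta_{\omega_0}\xi)$ and of $\varphi(\omega)\psi(\zeta_\omega\xi)$.

Restrict to the pairs where $\xi$ is within $\eps^2$ of $Y$. On the supports, the points $\omega_0$ and $\omega$ are then $O(\eps)$ apart, and the arguments of $\psi$ are $O(\eps^2)$ apart. So the two restricted integrals differ by a quantity that tends to zero with $\eps$, uniformly in $t$. By Lemma \ref{transl}, every pair satisfies the restriction for large $t$.

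By Lemma \ref{rec} and Proposition \ref{attached}(a), applied to the ergodic components of the finite quotient, $\fm$-almost every backward orbit spends a fixed positive proportion of its time in a fixed compact set. Averaging in $t$, Fatou's lemma then shows that the other quotient is finite. The restriction can now be removed, which proves the last claim. Both families are tight by (A3), so the masses are equal.
\end{proof}

Let $\cO$ be a compact orbit closure in $\Hr/V=p^{-1}(F\oplus E)/R$. Its image in $F\oplus E$ spans a bundle with bounded monodromy, so it lies in $F$.

\begin{defs}
Take $Y=R$. Let $\fm^\flat$ be locally the product of $\mu_N$ and of the invariant probability measure on $\cO$. It is invariant under $\Rel_z$ for $z\in R$, so it comes from a measure $\fm$ as above. We define $\mu_{N,\cO}$ as the image of $\fm^\sharp$ in $\cH$.
\end{defs}

This is a $U$-invariant probability measure carried by recurrent surfaces, and $a_{-t}\mu_{N,\cO}\to\mu_N$. The map $(\omega_0,\xi)\mapsto\omega$ is linear in period coordinates, which gives the description \eqref{model}.

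\subsection{Removing the expanded component}
\begin{lem}\label{removeE}
Let $\beta_E$ be the component of $p\xi$ in $E$. Almost surely, its norm at $a_{-t}\omega$ tends to zero exponentially.
\end{lem}

\begin{proof}
We may assume $\beta_E\ne0$. By Lemma \ref{growth} and the remark after it, there are $X\subsetneq N$ and $\lambda>0$ with the following property. Let $K$ and $\delta$ be given by Lemma \ref{rec}, and let $\tau$ be large. Then, starting from $K\cap N$, one step of the chain increases the logarithm of the norm of any vector of $E$ by at least $2\lambda\tau$ on average.

By continuity, the mean increase is at least $\lambda\tau$ for nearby points and vectors. Almost surely, this applies to $\beta_E$ at all visits to $K$ in the far past. At the other steps the mean increase is at least $-C$, by \eqref{green}.

Fix $\tau$ with $\delta\lambda\tau>C+2$, and run the chain from time $-2k\tau$ to time $-k\tau$. We apply Lemma \ref{rec}, Proposition \ref{attached}(a), Azuma's inequality and the Borel--Cantelli lemma. Almost surely, for all large $k$, the norm of $\beta_E$ is multiplied by at least $e^k$ between these two times. The lemma follows.
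\end{proof}

Let $\xi_E$ be the decaying lift of $\beta_E$ given by Lemma \ref{transl}. By uniqueness it is $U$-equivariant. So the law of $\omega-\xi_E$ is again ergodic and attached to $N$, and for this measure $p\xi\in F$.

\emph{In sections \ref{clt}, \ref{dimension} and \ref{drift} we assume that $\beta=p\xi$ lies in $F$.} By ergodicity, $\beta$ then lies in a single $\Theta$-orbit $\cO_F$.

\section{A central limit theorem for relative periods}\label{clt}

For $\omega_0\in N$ and $\beta\in F$, let $\eta$ be the holomorphic form on $\omega_0$ whose real part has class $\beta$. Let $j(\beta)\in\Hr$ be the relative class of $\operatorname{Re}\eta$. For a lift $\xi$ of $\beta$ we put
\[
S(\omega_0,\xi)=\xi-j(\beta)\in\ker p .
\]

\begin{lem}\label{bloch}
For a flat class $\xi$, the function $S$ is harmonic and $C\|\beta\|$-Lipschitz on each Teichm\"uller disc of $N$.
\end{lem}

\begin{proof}
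The Hodge star is flat on $F$, so $\eta$ has constant absolute periods. Its relative periods are therefore holomorphic, and $S$ is harmonic.

Under a Beltrami differential $\mu$, the variation of $\eta$ is an exact form $d\phi$ with $\bar\partial\phi=\mu\eta$. Let $\psi$ be any differential of the third kind with residues $\pm1$ at two singularities $z_1,z_2$. By Stokes' formula, $|\phi(z_2)-\phi(z_1)|\le C\|\mu\|_\infty\int|\eta\psi|$. So it suffices to bound $\int|\eta\psi|$, for $\|\beta\|=1$ and a suitable $\psi$.

By (A4), the projectivization of $N$ has a normal crossing compactification that maps to the moduli space of stable pointed curves. It is enough to argue near one of its points. There, the local monodromy contains a product $\gamma$ of positive powers $n_i$ of the Dehn twists about all the pinched curves $\gamma_i$. On $F$ the element $\gamma$ is both unipotent and isometric, hence trivial. Therefore $\sum n_i\beta(\gamma_i)^2=\pm\langle\beta,\gamma\beta\rangle=0$ for all $\beta\in F$. So $\eta$ has no period on the $\gamma_i$.

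The form $\eta$ is bounded in $L^2$. On a neck $zw=\text{const}$ it thus satisfies $|\eta|\le C(|z|+|w|)\,|dz/z|$. Take for $\psi$ a continuous local section of the bundle of stable logarithmic differentials. Then $|\psi|\le C|dz/z|$ on the necks and near the poles, and $\int|\eta\psi|$ is bounded.
\end{proof}

For a linear form $\vartheta$ on $\ker p$, let $q_\vartheta=|\nabla(\vartheta S)|^2$, where the gradient is taken along the disc. This is a bounded continuous function of $(\omega_0,\beta)$, for $\beta\in\cO_F$. Let $\Sigma(\vartheta)$ be its mean for the Haar lift of $\mu_N$. Then $\Sigma$ is a nonnegative quadratic form. We denote by $Y\subset\ker p$ the annihilator of its kernel.

\begin{lem}\label{gauss}
Let $(\omega_k,L_k)$ be generic, let $p\xi_k\in\cO_F$, and let $v$ be uniform in a subinterval of $[0,1]$. Then
\[
L_k^{-1/2}\bigl(S(a_{L_k}u_v\omega_k,\xi_k)-S(\omega_k,\xi_k)\bigr)
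\]
converges in law to the Gaussian measure with covariance $\Sigma$, whose support is $Y$. Moreover, for flat $\xi$ with $p\xi\in\cO_F$, the function $S\bmod Y$ is locally constant on $N$.
\end{lem}

\begin{proof}
Write $L=L_k$, and normalize $S$ to vanish at $\omega_k$. The function $\varphi=\exp(i\vartheta S/\sqrt L)$ is $O(L^{-1/2})$-Lipschitz and satisfies $\Delta\varphi=-q_\vartheta\varphi/L$. Let $m(t)$ be the m ean of $\varphi(a_tu_v\omega_k)$.

By Lemma \ref{growth}, the pairs $(a_tu_v\omega_k,p\xi_k)$ equidistribute to the Haar lift, which is $A$-ergodic. Cut $[0,L]$ into long windows of fixed length. On most windows the average of $q_\vartheta$ is close to $\Sigma(\vartheta)$, and on all of them $\varphi$ is almost constant. So \eqref{green} gives
\[
2\bigl(m(t)-1\bigr)=-\frac{\Sigma(\vartheta)}{L}\int_0^tm+o(1)\qquad(0\le t\le L).
\]
Hence $m(L)\to e^{-\Sigma(\vartheta)/2}$.

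If $\Sigma(\vartheta)=0$, then $\vartheta S$ is constant along $G$-orbits. The difference of its values at two points of an unstable leaf is then unchanged by $a_{-t}$. For recurrent points, this difference tends to zero along the return times. So $\vartheta S$ is constant on unstable leaves, and likewise on stable leaves. It is therefore locally constant.
\end{proof}

Let $\omega$ have law $\nu_{-L}$. A \emph{shadow} of $\omega$ is a measurable decomposition $\omega=\omega_0+e^{-L}\xi$, with $\omega_0\in N$, $p\xi\in\cO_F$ and $\|\xi\|=O(L)$. By Lemma \ref{bloch}, we obtain one by fixing a measurable decomposition for $\nu$ and applying $a_{-L}$. For each $X\subsetneq N$, the variable $f_X(\omega_0)$ is tight.

\begin{lem}\label{shadow}
For any shadows, as $L\to\infty$:
\begin{itemize}
\item[(a)] If $0\le t\le L-2\log L$, then $\dist(a_tu_v\omega,a_tu_v\omega_0)=o(1)$.
\item[(b)] At the point $a_Lu_v\omega$, we have $\xi=S(a_Lu_v\omega_0,\xi)+O(\log L)$.
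\end{itemize}
Moreover $Y\subset R$, and $\nu$-almost surely $S(\omega_0,\xi)\equiv z_0\pmod R$ for a constant $z_0$. So $\xi\bmod R$ lies in the compact orbit $\cO=j(\cO_F)+z_0$. Finally, the shadows obtained from a fixed decomposition satisfy $\|\xi\|=O(\sqrt L)$.
\end{lem}

\begin{proof}
The point $a_tu_v\omega_0$ is tight by Lemma \ref{rec}. At this point $\|\xi\|=O(L)$, by Lemma \ref{bloch}. The two orbits differ by $e^{t-L}\xi$, which proves (a).

The point $a_Lu_v\omega$ has law $\nu$. Let $\xi_*$ be the class in its fixed decomposition. Then $\xi_*=O(1)$ at this point, and $\xi-\xi_*\in R$. Go back by the time $2\log L$. Both shadows are then close to the orbit of $u_v\omega$. There, Lemma \ref{bloch} gives $\xi_*=O(\log L)$ and $\xi=S(a_Lu_v\omega_0,\xi)+O(\log L)$. This computes $\xi-\xi_*$ and proves (b).

It also shows that $S(a_Lu_v\omega_0,\xi)\bmod R$ is $O(\log L)$. By Lemma \ref{gauss} this forces $Y\subset R$. Hence $S\bmod R$ does not depend on the decomposition, and it is $U$-invariant. So it is constant.

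As $\cO$ is compact, there are shadows with $\|\xi\|=O(1)$. By (b) and Lemma \ref{gauss}, they differ from the fixed decomposition by an element of $R$ of size $O(\sqrt L)$.
\end{proof}

\section{Transverse dimension}\label{dimension}

For $\omega=\omega_0+\xi$ we put $\Pi(\omega)=\Pi(\omega_0)$. This plane is spanned by $px_0$ and $py$, where $x_0=x-\xi$. It does not depend on the decomposition, and it is constant along the orbits of $B$ and of $R$. We fix a locally finite family of small period charts. This section is devoted to the following result.

\begin{prop}\label{full}
For each $\eps>0$ there are arbitrarily large $s$ and sets $\cG$ with $\nu_{-s}(\cG)\ge1-\eps$, with the following property. Any subset of $\cG$ that lies in one chart, and on which $\Pi$ varies by at most $e^{-7s}$, has measure at most $e^{-(7d-\eps)s}$.
\end{prop}

There is nothing to prove if $d=0$, so we assume $n\ge2$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the exponents of $W$. We have $0<\lambda_1<1$, and we show in the appendix that $\lambda_1>\lambda_2$.

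\subsection{Algebraic planes}
Consider a real plane $P\subset H$ defined over a number field of degree at most $\dim\wedge^2H^1$. Its \emph{height} $\hgt(P,\omega)$ is the absolute logarithmic Weil height of its Pl\"ucker vector. Here we use the lattice $\wedge^2H^1(\mathbb Z)$ at the finite places, and the Hodge norm of $\omega$ at the infinite places. The height is Lipschitz and subharmonic on discs.

If $P$ is the graph of $T:\Pi\to W$, we put $\alpha(P,\omega)=-\log(\|Tpx_0\|+\|Tpy\|)$. We fix a small $c_0>0$ and define
\[
\cD_r=\{\omega:\ \text{some }P\text{ satisfies }\hgt(P,\omega)<c_0r\text{ and }\alpha(P,\omega)>r\}.
\]

\begin{lem}\label{dio}
We have $\nu_t(\cD_r)\le Ce^{-cr}$ for all $t$ and $r$.
\end{lem}

\begin{proof}
Suppose that all nonzero integral classes have Hodge norm at least $e^{-\ell}$, with $\ell\ge1$. Liouville's inequality, written in a reduced basis, shows that
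\begin{equation}\label{liou}
\text{two distinct planes of height at most $\ell$ are at distance at least $e^{-C\ell}$.}
\end{equation}
Put $\kappa=(1-\lambda_*)/2$ and $L=\eta r$, with $\eta$ small. Let $\omega$ have law $\nu_{t-L}$. Suppose that a plane $P$ shows that $a_Lu_v\omega\in\cD_r$. Then at $\omega$ we have $\hgt<(c_0+C\eta)r$ and $\alpha>(1-C\eta)r$.

Outside a set of probability $Ce^{-cL}$, the orbit visits a fixed compact set before time $L$. Then, if $c_0$ and $\eta$ are small, \eqref{liou} shows that $P$ is determined by $\omega$ alone. We can therefore apply our estimates in $v$ to this plane.

By \eqref{azuma}, its height decreases by at most $c_0\kappa L/4$ between the two times. Also $\|T(px_0+v\,py)\|\ge e^{-\kappa L-\alpha(P,\omega)}$, so by \eqref{forni} and \eqref{gap}, $\alpha$ decreases by at least $\kappa L-C$. Both statements fail with probability at most $Ce^{-cL}$. Outside this probability, the same plane $P$ shows that $u_v\omega\in\cD_{r+\kappa L/2}$.

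We iterate backward in time. The errors add up to $Ce^{-cr}$, and it remains to prove that the iteration almost surely fails. If it does not fail, we get a plane $P$ such that, for all large $t$,
\[
\hgt(P,a_{-t}\omega)\le C(c_0+\eta)t,\qquad\alpha(P,a_{-t}\omega)\ge\kappa t/4 .
\]
By \eqref{liou} such a plane is unique, even if the constants are slightly relaxed. If it exists with positive probability, we thus obtain an almost everywhere defined $U$-equivariant plane $P(\omega)$. Normalize its Pl\"ucker vector $\zeta$ to have symplectic area one.

Each Galois conjugate of $\zeta$ lies in the complexification of $\wedge^2H^\iota$, for a conjugate $H^\iota$ of $H$. By (A4) and (A5), this bundle is the sum of trivial lines and of irreducible bundles with positive top exponent. The trivial lines come from the symplectic forms and from $px_0\wedge py$, and the components along them are constant.

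The other components are $O(e^{C\eps t})$ at time $-\eps t$. We apply Lemma \ref{growth} to the shadows, between the times $-t$ and $-\eps t$, with $\eps$ small. It shows that these components are $o(1)$ at time $-t$. So $\hgt(P,a_{-t}\omega)=O(1)$, while $\alpha\to\infty$.

By Northcott's theorem, there are locally finitely many planes of bounded height. Proposition \ref{attached}(b) then shows that $\mu_N$ gives positive mass to a level set of $\Pi$. This is impossible, since $d>0$.
\end{proof}

\subsection{Information}
We now let $s\to\infty$, and we measure times and scales in units of $s$. Fix a large $T_0$, and take shadows $\omega_0$ at time $-T_0s$. For $-T_0<t<0$, let $m_t$ be the law of $a_{(t+T_0)s}u_v\omega_0$. These measures on $N$ have the following properties.
\begin{itemize}
\item They are averages of uniform measures on horocycle arcs whose length tends to infinity. In particular $u_vm_t-m_t\to0$ in total variation.
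\item Each $f_X$, for $X\subsetneq N$, is tight. By Lemma \ref{rec}, the event in \eqref{gap} has probability $o(1)$ as $L\to\infty$.
\item By Lemma \ref{shadow}(a), $m_t$ is coupled with $\nu_{ts}$ at distance $o(1)$, with the same plane $\Pi$. So $m_t(\cD_{rs})\to0$ for each $r>0$, after halving $c_0$.
\end{itemize}

Let $\cP$ be a partition of $N$, which may depend on $s$ and on $v_1,v_2,\dots$ We consider the random variable $-s^{-1}\log m_t(\cP(\omega))$. The variables of this kind that we use are tight. Their scale parameters can be taken in a countable dense set, as they depend on them in a Lipschitz way up to $o(1)$. Times are rational. Along a subsequence, all these variables converge jointly in law.

We denote the limit by $i(\cP)$, or by $i_t(\cP)$, and we put $i(\cP|\cQ)=i(\cP\vee\cQ)-i(\cQ)$. Two rules hold almost surely.
\begin{itemize}
\item[(I1)] Suppose that, outside a set of arbitrarily small measure, each atom of $\cQ$ meets at most $e^{(b+o(1))s}$ atoms of $\cP$. Then $i(\cP|\cQ)\le b$.
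\item[(I2)] We have $i(\cP|\cQ\vee\cQ')\le i(\cP|\cQ)$.
\end{itemize}
The first is proved by counting the light atoms. For the second, the ratio of the two conditional probabilities has mean at most one, and we apply Markov's inequality.

Thus the usual entropy inequalities hold \emph{pointwise}. In particular the mutual information $I(\cP;\cP'|\cQ)=i(\cP|\cQ)-i(\cP|\cP'\vee\cQ)$ is nonnegative, and it increases with $\cP$ and $\cP'$. We call a positive quantity \emph{tame} if its logarithm is $o(s)$. By (I1), linear changes of coordinates with tame distortion do not affect $i$.

Fix a small $\theta>0$. Constants $C$ will not depend on $\theta$, while constants $C_\theta$ may. Neither depends on $T_0$. Take a locally finite partition of $N$ into small pieces, with coordinates $(\ell,\Pi)$ where $\ell\in\mathbb L$. Let $\cC_r$ be its refinement by cubes of side $e^{-rs}$ in $\Pi$ and of side $e^{-\theta rs}$ in $\ell$. We put $\Phi(t,r)=\EE\,i_t(\cC_r)$.

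\subsection{A convexity inequality}
For a vector $w$ and a set of indices $J$, let $w_J$ be the vector with the same entries on $J$ and zeros elsewhere.

\begin{lem}\label{submod}
Let $h:\RR^k\to\RR$ be Lipschitz and submodular, and let $w$ have positive entries. Let $b\in\RR^k$, $\delta\ge0$ and $\emptyset\ne J\subsetneq\{1,\dots,k\}$ satisfy $b_i/w_i\ge b_j/w_j+\delta$ for all $i\in J$ and $j\notin J$. Then, on any bounded interval,
\begin{multline*}
\int\bigl(h(rw+b)+h(rw-b)-2h(rw)\bigr)\,dr+C|b|^2\\
\ge\int\bigl(h(rw+\delta w_J)+h(rw+\delta w_{J^c})-h(rw)-h(rw+\delta w)\bigr)\,dr\ \ge0 .
\end{multline*}
Here $C$ depends only on $w$ and on the Lipschitz constant.
\end{lem}

\begin{proof}
For $\gamma\in\RR^k$ put $\Psi(\gamma)=\int\bigl(h(rw+(\gamma_iw_i)_i)-h(rw)\bigr)\,dr$. This function is submodular. We compute modulo $O(|b|^2)$. Shifting $r$ shows that $\Psi(\gamma+c\mathbf1)=\Psi(\gamma)+\Psi(c\mathbf1)$. Applying submodularity to $\gamma$ and $c\mathbf1$, we get
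\[
\Psi(\gamma)\ge\Psi(\min(\gamma,c))+\Psi((\gamma-c)_+).
\]
Take $\gamma_i=b_i/w_i$. Up to a constant vector, write $\gamma=\sum\delta_l\mathbf1_{J_l}$, with nested sets $J_l$ and $\delta_l\ge0$. We can arrange that one term is $\delta\mathbf1_J$. Applying the previous inequality repeatedly to $\gamma$ and to $-\gamma$, we get
\[
\Psi(\gamma)+\Psi(-\gamma)\ge\sum_l\bigl(\Psi(\delta_l\mathbf1_{J_l})+\Psi(\delta_l\mathbf1_{J_l^c})-\Psi(\delta_l\mathbf1)\bigr).
\]
Each term on the right is nonnegative, by submodularity.
\end{proof}

\subsubsection*{Linear coordinates}
Fix a time step $\sigma\in(0,1]$, and put $r_0=10\sigma/\theta$. In each atom of $\cC_{r_0}$, choose a point $\omega_*$ and a bounded lift of $W$ to $V$. The points of the atom can be written $\exp(\Xi)(\omega_*+T)$, rescaled to area one, with $\Xi\in\operatorname{Lie}\mathbb L$ and $T=(T_1,T_2)\in W^2$. The plane $\Pi$ depends only on $T$.

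The element $g=a_{\sigma s}u_v$ acts linearly on $(\Xi,T)$. It distorts the chosen lift of $W$ by at most $e^{C\sigma s}$. For $r\ge C\sigma$, this distortion changes the coordinate $\ell$ by less than $e^{-\theta rs}$ on a set where $T$ varies by $e^{-rs+C\sigma s}$.

Hence, for $r\ge C_\theta\sigma$, the partition $g^{-1}\cC_r$ is equivalent in the sense of (I1) to the following one. We cut each atom of $\cC_{r_0}$ into translates of the box
\[
\|\operatorname{Ad}_g\Xi\|\le e^{-\theta rs},\qquad e^{\sigma s}\|T_1+vT_2\|_{g\omega_*}+e^{-\sigma s}\|T_2\|_{g\omega_*}\le e^{-rs}.
\]

\subsubsection*{Two independent boxes}
We compare the boxes of $v$ and $v'$. By (A5), the primitive parts of the bundles $\wedge^kW$ are irreducible. So, by Lemma \ref{growth}, the singular values of the cocycle on $W$ are the $e^{\lambda_k\sigma s}$, up to tame factors.

Let $k\le n/2$ satisfy $\lambda_k>\lambda_{k+1}$. The $k$-plane most contracted for $v'$ is isotropic and independent of $v$. By Lemma \ref{growth}, its volume grows at the top rate for $v$. So it makes a tame angle with the $(n-k)$-plane most contracted for $v$. The same holds with $v$ and $v'$ exchanged. Thus the two singular flags, taken at the gaps of the spectrum, are transverse with tame angles. This is also true in $\RR^2$ and in $\mathfrak{sl}_2$.

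Intersecting the flags, we get a basis of linear forms $z_k$ in $(\Xi,T)$, with tame distortion. In this basis, up to tame factors, the two boxes have sides $e^{-(rw_k+\sigma\chi_k)s}$ and $e^{-(rw_k-\sigma\chi_k)s}$. For the forms in $T$ we have $w_k=1$ and $\chi_k=\pm1+\lambda_j$. For the forms in $\Xi$ we have $w_k=\theta$ and $\chi_k\in\{0,\pm1,\pm2\}$.

For a vector $b$, let $h(b)$ be the mean of $i_t$ for the refinement of $\cC_{r_0}$ by the grid with mesh $e^{-b_ks}$ in $z_k$. By (I1) and (I2), $h$ is Lipschitz and submodular. Since $gm_t-m_{t+\sigma}\to0$ in total variation, we have for $r\ge C_\theta\sigma$
\[
h(rw)=\Phi(t,r),\qquad h(rw\pm\sigma\chi)=\Phi(t+\sigma,r).
\]
So Lemma \ref{submod} gives $\int(\Phi(t+\sigma,r)-\Phi(t,r))\,dr\ge-C_\theta\sigma^2$, on any interval of such $r$. We sum over consecutive steps and let $\sigma\to0$. This shows that
\begin{equation}\label{mono}
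\Phi(t,r)\text{ is nondecreasing in }t.
\end{equation}

\subsubsection*{Three defects}
From now on $\sigma=1$. Fix $0<\delta<\min(\lambda_1-\lambda_2,1-\lambda_1)$. Let $\phi_v\in W^*$ be the top singular form for $v$. Put
\[
l_v(T)=\phi_v(T_1+vT_2),\qquad M_v=\{T\mapsto\phi(T_1+vT_2):\ \phi\in W^*\}.
\]
Let $e_v\in W^2$ be a unit vector with $T_1+vT_2=0$ and with $T_2$ in the most contracted line for $v$. In the formulas below, a space of forms in $T$ stands for the grid with mesh $e^{-(r+\delta)s}$ in these forms. Let $\cY_r$ be the partition that records the line $\RR py$ at scale $e^{-\theta rs}$ in each piece. We define
\[
D_1(r)=I(l_v;e_{v'}^\perp|\cC_r),\qquad D_2(r)=I(M_v;M_{v'}|\cC_r),\qquad D_3(r)=\bigl(\theta\delta-i(\cY_{r+\delta}|\cC_r)\bigr)_+ .
\]

\begin{lem}\label{defect}
For $r_2\ge r_1\ge C_\theta$ and $k=1,2,3$,
\[
\int_{r_1}^{r_2}\EE D_k(r)\,dr\le2\int_{r_1}^{r_2}\bigl(\Phi(t+1,r)-\Phi(t,r)\bigr)\,dr+C_\theta .
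\]
\end{lem}

\begin{proof}
In Lemma \ref{submod}, the second integrand is the mean mutual information between the forms in $J$ and those in $J^c$, given $\cC_r$. For $J=\{\chi_k/w_k\ge1+\lambda_1\}$ this mutual information dominates $D_1$. For $J=\{\chi_k>0\}$ it dominates $D_2$. We check that in the latter case it also dominates $D_3$.

Let $z$ be the upper right entry of the $\mathfrak{sl}_2$-part of $\operatorname{Ad}_{u_v}\Xi$, and let $z'$ be the lower left entry of that of $\Xi$. We take both at scale $e^{-\theta(r+\delta)s}$. The form $z$ is in $J$, and it moves with speed close to one along horocycles. As $m_t$ is uniform on horocycle arcs, $i(z|\cC_r)=\theta\delta$.

The forms in $J^c$, together with $z'$, determine $z$. So the mutual information is at least $\theta\delta-i(z'|\cC_r)$. Finally, in the plane $\Pi$, the slope of the line $\RR py$ is $z'+O(\|\Xi\|^2)$. So $\cC_r$ and $\cY_{r+\delta}$ determine $z'$.
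\end{proof}

\subsection{A local dichotomy}
Let $D(r)$ be the sum of $D_1(r)+D_2(r)$ over all ordered pairs of distinct elements of $v_1,\dots,v_d$.

\begin{lem}\label{dich}
Almost surely, one of the following inequalities holds:
\[
i(\cC_{r+\delta/2}|\cC_r)\le C(D(r)+\theta),\qquad i(\cC_{r+\delta}|\cC_{r+\delta/2})\ge d\delta/2-C(D(r)+\theta).
\]
\end{lem}

\begin{proof}
Let $M$ be a space of forms in $T$, and let $0\le u\le\delta$. We denote by $h_u(M)$ the information of the grid with mesh $e^{-(r+u)s}$ in $M$, given $\cC_r$. For the space of all forms we denote this information by $d\cdot\pi(u)$. The function $\pi$ is nondecreasing and $1$-Lipschitz.

We first fix $u$ and compute modulo $O(D(r))$. The defects at depth $u$ are at most those at depth $\delta$. We write $l_k,M_k,e_k$ for $l_{v_k},M_{v_k},e_{v_k}$.

The bundle $\RR^2\otimes W$ is irreducible by (A5), and its top exponent is simple. By Lemma \ref{growth}, $|l_v(T)|$ is tame for any unit vector $T$ independent of $v$. So $l_1,\dots,l_d$ is a basis with tame determinant. The same holds for $e_1,\dots,e_d$, since the symplectic forms identify $e_k$ with a bounded multiple of $l_k$.

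Put $b_k=h_u(l_k)$ and $c_k=d\pi(u)-h_u(e_k^\perp)$. The defect $D_1$ gives $b_j=c_k$ for $j\ne k$, so all these numbers are equal. By subadditivity, $d\pi(u)\le\sum b_k$. The chain rule in the basis dual to $(e_k)$ gives $d\pi(u)\ge\sum c_k$. Hence $b_k=c_k=\pi(u)$. The defect $D_2$, for three indices, gives $h_u(M_k)=n\pi(u)$.

Let $M$ be the plane spanned by $\phi_{v_1}(T_1)$ and $\phi_{v_1}(T_2)$. Let $l\in M$ be the form $\phi_{v_1}(T_1+v_3T_2)$. It belongs to $\RR l_1+M_2$ and to $M_3$, and these two spaces span all forms. By submodularity,
\[
h_u(l)\le(n+1)\pi(u)+n\pi(u)-d\pi(u)=\pi(u).
\]
On the other hand, $M$ has tame determinant on some pair $e_j,e_k$. Conditioning on the other dual coordinates, we get $h_u(M)\ge c_j+c_k=2\pi(u)$.

We now use the argument of Marstrand's theorem, which applies because $v_3$ is independent of $M$. Let $m$ be the law of the two coordinates of $M$ on an atom of $\cC_r$, rescaled to unit size. Consider the strip of width $e^{-\delta s}$ around a point $z$, in the direction of the kernel of $l$. Its mass has mean at most $C\int\min(1,e^{-\delta s}/|z-z'|)\,dm(z')$ with respect to $v_3$. Summing over annuli, we obtain
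\[
h_\delta(l)\ge\min_{0\le u\le\delta}\bigl(h_u(M)+\delta-u\bigr).
\]
So $\pi(\delta)\ge2\pi(u)+\delta-u$ for some $u$. But $\pi(\delta)\le\pi(u)+\delta-u$. Modulo $O(D(r))$, the function $\pi$ therefore vanishes on $[0,u]$ and has slope one on $[u,\delta]$. The two cases of the lemma are $u\ge\delta/2$ and $u\le\delta/2$. The coordinates $\Xi$ contribute at most $C\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{full}}
\subsubsection*{Choice of a scale and of a time}
Fix a large integer $k_0$, and put $r_2=\theta^{-2k_0-2}$. Take $T_0\gg r_2^2$. We average Lemma \ref{defect} over the integers $t\in(-T_0,-r_2)$. The right side telescopes, so the average is at most $C_\theta$, uniformly in $k_0$. Hence there is a progression $(\rho_j)$ in $[r_1,r_2]$, with step $\delta/2$, such that
\begin{equation}\label{sumD}
\operatorname{average}_t\ \EE\sum_j\bigl(D(\rho_j)+D_3(\rho_j)\bigr)\le C_\theta .
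\end{equation}

Call the increment $i(\cC_{\rho_{j+1}}|\cC_{\rho_j})$ \emph{empty} if it is at most $C\theta$, and \emph{full} if it is at least $d\delta/2-C\theta$. Call $j$ a \emph{break} unless the increments $j$ and $j+1$ are both empty or both full.

Suppose that $D(\rho_j)\le\theta$. By Lemma \ref{dich}, either the increment $j$ is empty or the next one is full. So a run of such indices contains at most two breaks. By \eqref{sumD}, the mean number of breaks is at most $C_\theta$.

Therefore, for some $\rho=\theta^{-k}$ with $k_0<k\le2k_0$, the mean probability of a break in $[\theta\rho,\rho]$ is at most $C_\theta/k_0$. If there is no such break, then
\begin{equation}\label{alt}
i_t(\cC_\rho)\le C\theta\rho\qquad\text{or}\qquad i_t(\cC_\rho)\ge(d-C\theta)\rho .
\end{equation}

Put $\kappa=(1-\lambda_*)/4$ and $L=\lfloor\eta\rho\rfloor$. Here $\eta$ is a small constant independent of $\theta$, and $\theta\ll\kappa\eta$. We have $i(\cY_{r+\delta}|\cY_r)\ge\theta\delta-D_3(r)$. So, by \eqref{sumD}, the inequality
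\begin{equation}\label{ydim}
i_t(\cY_{\kappa L/\theta})>\kappa L/2
\end{equation}
fails with mean probability at most $C_\theta/\rho$.

If $k_0$ is large, we can thus find a time $t$ with the following property. With probability at least $1-\theta$, the alternative \eqref{alt} holds at both times $t$ and $t-L$, and \eqref{ydim} holds at time $t$. Here the two times are coupled by $a=a_{Ls}$.

\subsubsection*{A closing argument}
We claim that, on this event, the first case of \eqref{alt} almost never occurs at time $t$. Assume the contrary.

Refine $\cC_\rho$ to the scale $e^{-3Ls}$ in $\ell$, and pull back by $a$. Each atom then has small diameter, and $\Pi$ varies on it by $O(e^{-(\rho-2L)s})$. By (I1), $i_{t-L}(\cC_\rho)\le i_t(\cC_\rho)+C(L+\theta\rho)$. So the first case also occurs at time $t-L$.

For large $s$ we thus get a set $\Omega$, of $m_{t-L}$-measure bounded below, with the following properties.
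\begin{itemize}
\item The sets $\Omega$ and $a\Omega$ lie in a fixed compact set. On the segments between them, the mean of $\Lambda$ is at most $\lambda_*$.
\item The set $\Omega$ meets at most $e^{C\theta\rho s}$ atoms of $\cC_\rho\vee a^{-1}\cC_\rho$.
\item The atoms of $\cY_{\kappa L/\theta}$ that meet $a\Omega$ have mass at most $e^{-\kappa Ls/2}$.
\end{itemize}
After discarding a set of measure $o(1)$, the set $\Omega$ meets each of its atoms in measure at least $e^{-2C\theta\rho s}$.

Let $\omega\in\Omega$. We look for $\omega'\in\Omega$ in the same atom, such that
\[
|\langle x(\omega),x(\omega')\rangle|\ge e^{-\kappa Ls},\qquad|\langle y(a\omega),y(a\omega')\rangle|\ge ce^{-\kappa Ls}.
\]
Here and in the rest of this proof we omit $p$. The first condition fails on a set of measure at most $Ce^{-\kappa Ls}$, because the measure is uniform on horocycle arcs. The second fails on a subset of $\Omega$ of measure at most $Ce^{-\kappa Ls/2}$. Since $\theta\ll\kappa\eta$, such a point $\omega'$ exists.

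Let $\gamma\in Sp(H^1(\mathbb Z))$ be the monodromy of the loop $\omega\to\omega'\to a\omega'\to a\omega\to\omega$. It preserves $H$, and its norm is $O(e^{2Ls})$. Up to an error $O(e^{-(\rho-2L)s})$, it is block diagonal for the splitting $\Pi\oplus H^0$ at $\omega$. By \eqref{forni}, the block on $H^0$ has norm $O(e^{2\lambda_*Ls})$.

Let us compute the trace of the block on $\Pi$. Let $(x',y')$ be the periods of $\omega'$. Up to the same error, and with bounded coefficients,
\begin{align*}
x&=b_1x'+b_2y',&\gamma x'&=c_1x+c_2e^{-2Ls}y,\\
y&=b_3x'+b_4y',&\gamma y'&=c_3e^{2Ls}x+c_4y .
\end{align*}
By the choice of $\omega'$, both $|b_2|$ and $|c_3|$ are at least $ce^{-\kappa Ls}$. So the trace $b_2c_3e^{2Ls}+O(1)$ has modulus at least $ce^{(2-2\kappa)Ls}$. This is much larger than the norm of the other block.

On $\Pi$, the operator $\gamma+\gamma^{-1}$ is multiplication by this trace, up to the same error. So it has exactly two dominant eigenvalues, counted with multiplicity. Their generalized eigenspaces span a real plane $P\subset H$, at distance $O(e^{-(\rho-2L)s})$ from $\Pi$.

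The Pl\"ucker vector of $P$ is an eigenvector of the integral matrix $\wedge^2(\gamma+\gamma^{-1})$, for a simple eigenvalue. So $P$ is algebraic, of degree at most $\dim\wedge^2H^1$ and of height at most $CLs$. If $\eta$ is small, this means that $\omega\in\cD_{\rho s/2}$. This contradicts $m_{t-L}(\cD_{\rho s/2})\to0$, and the claim is proved.

\subsubsection*{Conclusion}
We have shown that $\Phi(t,\rho)\ge(d-C\theta)\rho$. By \eqref{mono}, the same holds at time $-\rho/7$. The coordinate $\ell$ contributes at most $C\theta\rho$ to $i(\cC_\rho)$, and the coordinate $\Pi$ at most $d\rho$. By Markov's inequality, the information of $\Pi$ is thus at least $(d-C\sqrt\theta)\rho$, with probability at least $1-\sqrt\theta$. By the coupling and (I1), this also holds for $\nu_{-\rho s/7}$. Taking $\theta$ small, and renaming $\rho s/7$ as $s$, we get the proposition. \qed

\section{Additional invariance}\label{drift}

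Let $Z$ be the largest subspace of $R$ whose translations preserve $\nu$. We choose a complement $Z'$ of $Z$ in $R$.

\begin{prop}\label{inv}
\begin{itemize}
\item[(a)] If $\nu(N)=1$, then $\nu$ is preserved by some $\Rel_z\circ a_\tau$ with $z\in R$ and $\tau\ne0$.
\item[(b)] In all cases, $Y\subset Z$.
\end{itemize}
\end{prop}

We prove the two statements together, by contradiction. In case (a) we take $\xi=0$ and put $w_L=1$. In case (b) we fix a measurable decomposition $\omega=\omega_0+\xi$ and put $w_L=\sqrt L$. We fix a small $\eps>0$.

\subsection{Typical points}
For $q=\Rel_z\circ u_v$ in a small fixed box $\mathcal B\subset U\times Z$, we put $\omega^q=a_Lqa_{-L}\omega$. Let $q$ be uniform in $\mathcal B$. There are sets $\cG_L$, of measure at least $1-\eps$, with the following properties as $L\to\infty$, uniformly for $\omega\in\cG_L$.
\begin{itemize}
\item[(G1)] The point $a_{-L}\omega$ lies in a fixed compact set, and $\|\xi\|\le C\sqrt L$ there.
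\item[(G2)] The unit classes of $p^{-1}(F)$ at $\omega_0$ have norm $O(L^3)$ at $\omega^q$.
\item[(G3)] Every limit law of $(q,\omega^q)$ is $\mathrm{Leb}\otimes\nu$. In case (b), every limit law of $(q,\omega^q,\xi/\sqrt L)$ is the product of $\mathrm{Leb}\otimes\nu$ and of a translate of the Gaussian measure on $Y$.
\end{itemize}

Property (G1) comes from Lemma \ref{shadow}. For (G2), we apply Lemma \ref{bloch} along the shadow, and the trivial bound during the last time $2\log L$.

The first part of (G3) is the mean ergodic theorem for $U$, applied for each $z\in Z$. By Lemmas \ref{gauss} and \ref{shadow}(b), the limit of $\xi/\sqrt L$ is Gaussian and independent of $q$. The joint limit is invariant under the action of $U$ on $\omega^q$ alone, since this changes $v$ by $O(e^{-2L})$. As $\nu$ is ergodic, the joint limit is a product.

\subsection{Shearing}
Let $\Omega$ be a set of measure at least $1-\eps$ on which $(\omega_0,\xi)$ stays in a compact set. For large $s$, cut $\Omega$ into $e^{(5d+o(1))s}$ pieces, such that on each piece $\Pi$ varies by at most $e^{-5s}$, and $\omega_0$ and $\xi$ vary by at most $s^{-4}$.

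On each piece we can write $\omega_0=k\,n\,\omega_*+O(e^{-5s})$, for a fixed $\omega_*$. Here $k$ is a product of an element of $B$ and of a horizontal translation in $R$. The element $n=(c,b)$ lies in the Abelian group of maps $y\mapsto y+cx+b$, with $c\in\RR$ and $b\in R$. Both $k$ and $n$ are within $O(s^{-4})$ of the identity.

Fix a small $\delta>0$. For $\sqrt s\le L\le s$, let $\cP_L$ be the partition of $\Omega$ obtained by cutting the pieces with mesh
\[
\delta e^{-2L}/w_L\ \text{ in }c,\qquad\delta e^{-2L}\ \text{ in }b_{Z'},\qquad\delta e^{-L}\ \text{ in }b_Z .
\]

\begin{lem}\label{shear}
Let $\omega,\omega'\in\cG_L$ lie in the same atom of $\cP_L$. Then $w_Le^{2L}(c'-c)$ and $e^{2L}(b'-b)_{Z'}$ tend to zero uniformly as $s\to\infty$.
\end{lem}

\begin{proof}
Along a subsequence, these quantities converge to limits $c_*$ and $b_*$. We may also assume that $e^L(b'-b)_Z$ converges. We have
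\[
a_{-L}\omega_0'=\ell\,a_{-L}\omega_0+O(e^{-3s}),\qquad\ell=a_{-L}\,k'n'n^{-1}k^{-1}\,a_L\in\mathbb L .
\]
The element $\ell$ is within $O(\delta)$ of the identity. So for $q=(v,z)$ in a smaller box we can write $q\ell=\ell_qq'$, with $q'\in\mathcal B$. Here $\ell_q$ is a lower triangular matrix, followed by a translation whose horizontal part lies in $Z'$. The maps $q\mapsto q'$ converge to a local diffeomorphism.

We compute $\ell_q$. Its upper left entry is $e^{\tau}=1+ve^{2L}(c'-c)+O(s^{-4})$. Its horizontal translation part is $ve^L(b'-b)_{Z'}+O(s^{-4}e^{-L})$. Conjugation by $a_L$ multiplies the latter by $e^L$, and it contracts the lower left entry and the vertical translation part.

The points $q'a_{-L}\omega$ and $qa_{-L}\omega'$ are joined by a short segment in a period chart. Its image under $a_L$ is a segment from $\omega^{q'}$ to $\omega'^{\,q}$. Let $(x,y)$ be the periods of $\omega^{q'}$. By the computation above, and by (G2) applied to $\xi'-\xi$, the vector of this segment is
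\[
\bigl((e^\tau-1)(x-\xi)+vb_*,\ (e^{-\tau}-1)y\bigr)+o(1).
\]

In case (a), the limit segment joins a point to its image under $\Rel_{vb_*}\circ a_\tau$, where $e^\tau=1+vc_*$. This segment exists at $\nu$-almost every point, and the end point of a segment depends continuously on its data. We apply (G3) to both $\omega$ and $\omega'$. It shows that $\nu$ is an average of the $U$-invariant measures $\Rel_{vb_*}a_\tau\nu$.

By ergodicity, almost all of these measures are equal to $\nu$. By continuity, this holds for all $v$ in an interval. As (a) is assumed to fail, $c_*=0$. Then the line $\RR b_*$ preserves $\nu$, so $b_*\in Z\cap Z'=0$.

In case (b) we have $\tau\to0$. The limit vector is the horizontal translation by $v(b_*-c_*g)$, where $g$ is the Gaussian variable of (G3). As before, these translations preserve $\nu$, for all $v$ in an interval and all $g$ in a translate of $Y$. So $b_*-c_*g\in Z$ for all these $g$. As $Y\not\subset Z$, we get $c_*=0$, and then $b_*=0$.
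\end{proof}

\subsection{Proof of Proposition \ref{inv}}
We estimate in two ways the Shannon entropy of $\cP_s$, for the normalized restriction of $\nu$ to $\Omega$.

Fix a large integer $J$. An atom of $\cP_L$ meets at most $e^{CJ}$ atoms of $\cP_{L+J}$. By Lemma \ref{shear}, its intersection with $\cG_L$ meets at most $Ce^{J\dim Z}$ of them when $s$ is large. Hence $\Ent(\cP_{L+J}|\cP_L)\le J\dim Z+C+C\eps J$, where $C$ depends only on $\dim R$. Summing over $L$, we get
\begin{equation}\label{upper}
\Ent(\cP_s)\le(5d+\dim Z+\tfrac12)s .
\end{equation}

Now take $s$ and $\cG$ as in Proposition \ref{full}. For an atom $P$ of $\cP_s$, put $P^-=a_{-s}(P\cap\cG_s)$. This set has small diameter. On the coordinate $T$ of section \ref{dimension}, the map $a_{-s}$ preserves volume and contracts by at most $e^{-2s}$. So the planes $\Pi$ of the points of $P^-$ are covered by $Ce^{2ds}$ sets of diameter $e^{-7s}$.

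Suppose that two points of $P^-$ differ by a small element $(v,z)$ of $U\times Z$. The formula for $\ell$, with (G1), shows that $v=O(e^{-2s})$ and $z=O(se^{-s})$. So there are $e^{(2+\dim Z-o(1))s}$ elements $q\in\mathcal B$ such that, for each $P$, the sets $qP^-$ are pairwise disjoint. These sets have the same measure and the same planes $\Pi$.

Each $q$ preserves $\nu_{-s}$. So the sum over $P$ of the mean of $\nu_{-s}(qP^-\setminus\cG)$ is at most $\eps$. Discard sets $P^-$ of total measure at most $2\eps$. For the remaining ones, at least half of the mass of $\bigcup_qqP^-$ lies in $\cG$. By Proposition \ref{full},
\[
e^{(2+\dim Z-o(1))s}\,\nu_{-s}(P^-)\le Ce^{2ds}e^{-(7d-\eps)s}.
\]
By concavity of the entropy, it follows that
\[
\Ent(\cP_s)\ge(1-C\eps)(5d+\dim Z+2-2\eps)s .
\]
For small $\eps$, this contradicts \eqref{upper}. \qed

\section{Proof of the Main Theorem}\label{end}

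Let $\nu$ be ergodic and attached to $N$. We treat three cases, in increasing generality.

\subsection{Measures carried by $N$}\label{e1}
Assume that $\nu(N)=1$. The symmetry given by Proposition \ref{inv}(a) is conjugate to $a_\tau$ by some $\Rel_z$, with $z\in R$. So $\nu'=\Rel_z\nu$ is $a_\tau$-invariant, and it is attached to $N$. By Proposition \ref{attached}(b), the average of $a_t\nu'$ over a period is $\mu_N$. As $\mu_N$ is $U$-ergodic, $\nu'=\mu_N$. Hence $\nu=\mu_N$.

\subsection{The case $p\xi\in F$}\label{e2}
By Lemma \ref{shadow}, $\xi\bmod R$ lies in $\cO=j(\cO_F)+z_0$. Since $S\bmod Y$ is locally constant, the condition $S(\omega_0,\xi)\equiv z_0\pmod Y$ determines the decomposition of $\omega$ modulo $Y$. So $\nu$ lifts to a $U$-invariant measure on pairs $(\omega,\xi\bmod Y)$. By Proposition \ref{inv}(b), this lift is $Y$-invariant. It is therefore of the form $\fm^\sharp$, for the subspace $Y$.

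By Lemma \ref{mass}, $\fm^\flat$ is a $U$-invariant probability measure. Let $\nu^\flat$ be its image in $N$. The measures $a_{-t}\nu^\flat$ and $\nu_{-t}$ have the same limits, and these give no mass to any $X\subsetneq N$. So almost every ergodic component of $\nu^\flat$ is attached to $N$. By section \ref{e1}, $\nu^\flat=\mu_N$.

The class $\xi\bmod Y$ is determined by $\beta\in\cO_F$. Hence $\fm^\flat$ is the Haar lift of $\mu_N$. This lift is invariant under all of $R$. Integrating $z*\fm$ over a complement of $Y$ in $R$ thus gives the measure used to define $\mu_{N,\cO}$, and it does not change the image of the $\sharp$-quotient in $\cH$. So $\nu=\mu_{N,\cO}$.

\subsection{The expanded component vanishes}
In general, section \ref{e2} shows that the law of $\omega-\xi_E$ is some $\mu_{N,\cO}$. This measure is ergodic, as a factor of $\nu$. Assume that $\beta_E\ne0$.

The conditional laws of $\beta_E$ form a $U$-equivariant family of probability measures $m$ on $E$, over $\mu_{N,\cO}$. For small $\eps$, the set of linear forms $\phi$ on the span of $m$ with $\int\min(1,|\phi|)\,dm\le\eps$ is a compact neighborhood of zero. Take the John ellipsoid of its convex hull. It defines a nonzero, positive semidefinite, $U$-invariant measurable section of $\operatorname{Sym}^2E$.

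By ergodicity, the $U$-invariant sections form a finite dimensional space. The semidefinite ones form a closed salient cone in it. The Abelian group $R$ preserves this cone, so it has an eigenvector in it. Along $\Rel_z$, the norm of the cocycle is $O(|z|^2)$ as $|z|\to\infty$, as one sees by conjugating with $a_{-t}$ for $t=\log|z|+C$. So the eigencharacter is trivial.

We thus have a section that is invariant under $U$ and $R$. Its pullback to $\cT$ is invariant under both actions of $R$, so it descends to the $\flat$-quotient. We pull it back to $\widehat N$. In the finite dimensional space of $U$-invariant sections over $\widehat N$, we average under $\Theta$ and then take an eigenvector of $A$ in the cone. We get a nonzero semidefinite section $\sigma$ over $\mu_N$ such that
\[
u_v\sigma(\omega)=\sigma(u_v\omega),\qquad a_t\sigma(\omega)=e^{2\lambda t}\sigma(a_t\omega).
\]
By Lemma \ref{growth} and (A4) we have $\lambda>0$, and by \eqref{forni} we have $\lambda<1$.

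For a typical $\omega$, the element $g^{-1}\sigma(g\omega)$ of $\operatorname{Sym}^2E_\omega$ depends only on the bottom row $w$ of $g$. We denote it by $\sigma_w$. It is homogeneous of degree $2\lambda$ in $w$.

Consider the pairing $\langle\sigma_w,\sigma_{w'}\rangle$ induced by the symplectic form, where $w,w'$ are the rows of $g\in G$. It is the value at $g\omega$ of an $A$-invariant function on $N$, so it is a constant $c$. By homogeneity,
\[
\langle\sigma_{(v,1)},\sigma_{(v',1)}\rangle=c\,|v-v'|^{2\lambda}\qquad\text{for almost all }v,v'.
\]
The left side is a kernel of finite rank. Since $0<\lambda<1$, the translates of $|v|^{2\lambda}$ span a space of infinite dimension. So $c=0$.

The images of the $\sigma_w$ then span an isotropic $G$-invariant subbundle, which has the exponent $\lambda>0$. This contradicts (A4). Hence $\beta_E=0$, and $\nu=\mu_{N,\cO}$.

\subsection{The converse and the corollaries}
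Under $\mu_{N,\cO}$, almost every backward orbit is asymptotic to an orbit that equidistributes in $N$. By the uniqueness in Proposition \ref{attached}(c), almost every point thus determines $N$, and then $\cO$. So distinct pairs give mutually singular measures. The ergodic components of $\mu_{N,\cO}$ are of the form $\mu_{N',\cO'}$, by what we have proved. Hence $\mu_{N,\cO}$ is ergodic, and the Main Theorem follows. \qed

\medskip
The convergence in Corollary \ref{c1} is Lemma \ref{mass}. If $F=0$, then $\cO$ is a single point of $\ker p/R$, which gives the second assertion.

In Corollary \ref{c2}, the hypothesis excludes horizontal saddle connections, so each ergodic component is some $\mu_{N,\cO}$. We have $y\in V$, and $V$ is defined over a number field. The hypothesis therefore forces $V=\Hr$. Then $N=\cH$ and $\cO=\{0\}$.

\appendix
\section*{Appendix. Simplicity of the top exponent}

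For a stratum, the following statement is contained in \cite{AV}. For a general $N$ we adapt the arguments of Guivarc'h--Raugi and Goldsheid--Margulis for random matrices (see also \cite{BF}).

\begin{NNprop}
If $W\ne0$, then the top Lyapunov exponent of $W$ for $\mu_N$ is simple.
\end{NNprop}

\begin{proof}
We have $\lambda_1>0$, since $W\cap F=0$. Let $m$ be the multiplicity of $\lambda_1$. Trivialize $W$ along a typical disc. For almost every boundary point $b$, let $D(b)$ be the space of vectors that decay at the rate $\lambda_1$ along the rays to $b$. It is isotropic, of dimension $m$. On the geodesic from $b$ to $b'$, the top Lyapunov space is $D(b)$, and it projects isomorphically onto $W/D(b')^\perp$.

We first show that the law of $D(b)$ gives no mass to any proper subvariety of the isotropic Grassmannian. A hypersurface is defined by a vector in an irreducible representation of $Sp(W)$, whose highest weight is a multiple of that of $\wedge^mW$. The top exponent of the corresponding bundle is simple. If $D(b)$ lies in the hypersurface, this vector grows at less than the top rate along the ray to $b$. By (A5) and Lemma \ref{growth}, this has probability zero.

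Choose an $A$-invariant probability measure over $\mu_N$ on the projectivization of the top Lyapunov bundle. We use Ledrappier's theorem \cite{Le}. It says that, if a cocycle has equal exponents and is measurable for a monotone generating $\sigma$-algebra, then the fiber measures of any invariant measure are measurable for this $\sigma$-algebra.

As in \cite[\S4]{EM}, we apply it to partitions subordinate to the two horocycle flows. The fiber measure on $\mathbb PD(b)$ is then independent of $b'$. We denote it by $\eta_b$. Its image in $\mathbb P(W/D(b')^\perp)$ is independent of $b$.

Thus, for almost all $b_1,b_2,b_3$, the projection $D(b_1)\to D(b_3)$ along $D(b_2)^\perp$ takes $\eta_{b_1}$ to $\eta_{b_3}$. Projecting back along $D(b_4)^\perp$, we get an element of the stabilizer of $\eta_{b_1}$ in $PGL(D(b_1))$. This stabilizer is algebraic \cite[\S3.2]{Zi}. By Zariski density, it contains this element for all isotropic spaces $D_2,D_3,D_4$ for which the projections are defined and invertible.

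Take for $D_2$ and $D_4$ the graphs of invertible symmetric matrices $S_2,S_4$ in the symplectic space $D(b_1)\oplus D_3$. The element obtained is $S_4^{-1}S_2$. Every invertible matrix is of this form, so $\eta_{b_1}$ is invariant under $PGL_m(\RR)$. This is possible only if $m=1$.
\end{proof}

\begin{thebibliography}{EMaM}\small
\bibitem[At]{At} J. Athreya, \emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}, Geom. Dedicata 119 (2006).
\bibitem[AEM]{AEM} A. Avila, A. Eskin, M. M\"oller, \emph{Symplectic and isometric $SL(2,\RR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).
\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel, J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem[AV]{AV} A. Avila, M. Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. 198 (2007).
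\bibitem[BF]{BF} U. Bader, A. Furman, \emph{Lyapunov spectrum via boundary theory I}, arXiv:2504.09731.
\bibitem[BSW]{BSW} M. Bainbridge, J. Smillie, B. Weiss, \emph{Horocycle dynamics: new invariants and eigenform loci in the stratum $\cH(1,1)$}, Mem. Amer. Math. Soc. 280 (2022).
\bibitem[BH]{BH} T. B\'enard, W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv preprint (2024).
\bibitem[B]{B} C. Boissy, \emph{Degenerations of quadratic differentials on $\mathbb{CP}^1$}, Geom. Topol. 12 (2008).
\bibitem[BEW]{BEW} C. Bonatti, A. Eskin, A. Wilkinson, \emph{Projective cocycles over $SL(2,\RR)$ actions: measures invariant under the upper triangular group}, Ast\'erisque 415 (2020).
\bibitem[CW]{CW} K. Calta, K. Wortman, \emph{On unipotent flows in $\cH(1,1)$}, Ergodic Theory Dynam. Systems 30 (2010).
\bibitem[CKS]{CKS} J. Chaika, O. Khalil, J. Smillie, \emph{On the space of ergodic measures for the horocycle flow on strata of Abelian differentials}, arXiv preprint (2021).
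\bibitem[CSW]{CSW} J. Chaika, J. Smillie, B. Weiss, \emph{Tremors and horocycle dynamics on the moduli space of translation surfaces}, arXiv preprint (2020).
\bibitem[CWY]{CWY} J. Chaika, B. Weiss, F. Ygouf, \emph{Horocycle dynamics in rank one invariant subvarieties I}, arXiv preprint (2023).
\bibitem[EFW]{EFW} A. Eskin, S. Filip, A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).
\bibitem[EMaM]{EMaM} A. Eskin, J. Marklof, D. Witte Morris, \emph{Unipotent flows on the space of branched covers of Veech surfaces}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[EMS]{EMS} A. Eskin, H. Masur, M. Schmoll, \emph{Billiards in rectangles with barriers}, Duke Math. J. 118 (2003).
\bibitem[EMZ]{EMZ} A. Eskin, H. Masur, A. Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).
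\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\RR)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\RR)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem[Fi1]{Fi1} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).
\bibitem[Fi2]{Fi2} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).
\bibitem[Fo1]{Fo1} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).
\bibitem[Fo2]{Fo2} G. Forni, \emph{Limits of geodesic push-forwards of horocycle invariant measures}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem[HS]{HS} M. Hochman, P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
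\bibitem[Le]{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186 (1986).
\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi, Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv preprint (2022).
\bibitem[Ma]{Ma} N. Makarov, \emph{Probability methods in the theory of conformal mappings}, Leningrad Math. J. 1 (1990).
\bibitem[MT]{MT} G. Margulis, G. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).
\bibitem[MZ]{MZ} H. Masur, A. Zorich, \emph{Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials}, Geom. Funct. Anal. 18 (2008).
\bibitem[MW]{MW} Y. Minsky, B. Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).
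\bibitem[Ra]{Ra} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).
\bibitem[Wr]{Wr} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of Abelian differentials}, Geom. Topol. 18 (2014).
\bibitem[Zi]{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
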